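# The covering radius of lattice polytopes and polyhedral adjunction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a lattice $d$-polytope $P$ has covering radius at most $(d-1+\mu(P))/2$, where $\mu(P)$ is the $\mathbb Q$-codegree of polyhedral adjunction theory. In particular, a lattice polytope with an interior lattice point has covering radius at most $d/2$, as conjectured by Codenotti, Santos and Schymura. We also prove their discrete Hadwiger conjecture, and the conjecture of González Merino and Schymura on covering minima of terminal simplices. The conjectured list of extremal polytopes is incomplete in every dimension $d\ge4$: the extremal simplices are governed by exact covering systems. As a by-product, we prove that a lattice polytope of degree $s$ and dimension greater than $2s$ has width one, and we improve the quadratic Cayley bound of Haase, Nill and Payne to $4s-2$. The constant $4$ is optimal.

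## 1. Introduction

### 1.1 The problem and previous results

The *covering radius* of a convex body $K\subset\mathbb R^d$ is
$$\rho(K)=\min\{t\ge0: tK+\mathbb Z^d=\mathbb R^d\}.$$
A body is *hollow* if its interior contains no lattice point. For $t>0$, the body $tK$ has a hollow translate exactly when $t\le\rho(K)$. The $j$-th *covering minimum* $\rho_j(K)$ of Kannan and Lovász [KL] is the largest covering radius of a $j$-dimensional rational projection of $K$.

Lower-dimensional polytopes are measured in the lattice of their affine hull, and projections in the projected lattice. We write $\operatorname{Vol}$ for normalized volume, so unimodular simplices, including points, have volume $1$.

Let $T_d=\operatorname{conv}(e_1,\dots,e_d,-e_1-\dots-e_d)$. González Merino and Schymura [GS] proved that $\rho(T_d)=d/2$. Codenotti, Santos and Schymura [CSS] stated the following conjectures, the second of which comes from [GS].

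- **A.** Every non-hollow lattice $d$-polytope satisfies $\rho(P)\le d/2$. Equality holds exactly for those obtained from the simplices $T_l$ by direct sums and lattice translations.
- **B.** $\rho_j(T_n)=j/2$ for $1\le j\le n$.
- **C** (discrete Hadwiger inequality). Let $S$ be a simplex with $0$ in its interior and with vertices on rational rays. Then $\rho(S)\le\frac12\sum_v\operatorname{Vol}(\pi_vS)/\operatorname{Vol}(S)$, where $\pi_v$ is the projection along the vertex $v$.
- **D.** A lattice $d$-polytope with $k\ge1$ interior lattice points satisfies $\rho(P)\le\frac{d-1}2+\frac1{k+1}$. (There is also an equality clause extending that of A.)

In [CSS], Conjecture A is proved for $d\le3$, Conjectures C and D for $d=2$, and Conjecture C up to a factor $2$ in general. Conjecture B is shown there to be equivalent to the inequality in A.

The latest progress I know of is due to Krivokuća [Kr]. Her bounds include
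$$\rho_j(T_n)\le\frac12+\sum_{i=0}^{j-2}\frac{n-i}{n-i+1},$$
which tends to $j-\frac12$ as $n\to\infty$. Thus a factor of about $2$ remained in high dimension.

### 1.2 New results

Let $P$ be a lattice $d$-polytope, $d\ge1$. For a facet $F$, let $d_F$ be the lattice distance from $F$. The *$\mathbb Q$-codegree* studied by Di Rocco, Haase, Nill and Paffenholz [DHNP] is
$$\mu(P)=\Big(\max_{p\in P}\min_F d_F(p)\Big)^{-1}.$$
The maximizing points form the *core* of $P$. Put $\operatorname{Vol}(\partial P)=\sum_F\operatorname{Vol}(F)$.

**Theorem 1.** *Every lattice $d$-polytope satisfies*
$$\rho(P)\le\frac{d-1}2+\frac{\operatorname{Vol}(\partial P)}{2\operatorname{Vol}(P)}\le\frac{d-1+\mu(P)}2 .$$

Both inequalities are equalities for segments, for unimodular simplices and for $T_d$.

**Corollary 2.** *Every non-hollow lattice $d$-polytope satisfies $\rho(P)\le d/2$, and equality forces $P$ to be reflexive. Moreover, $\rho_j(T_n)=j/2$ for all $1\le j\le n$.*

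Here *reflexive* means that some interior lattice point has lattice distance $1$ from every facet.

Conjecture C holds too, and not only for simplices.

**Theorem 3.** *Let $P$ be a $d$-polytope with $0$ in its interior and with all vertices on rational rays. Then*
$$\rho(P)\le\frac{1}{2\operatorname{Vol}(P)}\sum_{v\text{ vertex}}\operatorname{Vol}(\pi_vP).$$

The equality clause of Conjecture A is false. For a lattice simplex with vertices $v_0,\dots,v_d$ and opposite facets $F_0,\dots,F_d$, call the numbers $h_i=d_{F_i}(v_i)$ its *heights*.

**Theorem 4.**

(a) *A non-hollow lattice $d$-simplex has covering radius $d/2$ if and only if there are integers $c_0,\dots,c_d$ such that each $z\in\mathbb Z^d$ satisfies exactly one of the congruences $d_{F_i}(z)\equiv c_i\pmod{h_i}$.*

(b) *The height tuples $(h_0,\dots,h_d)$ of these simplices are precisely the tuples of moduli of partitions of $\mathbb Z$ into $d+1$ residue classes (exact covering systems).*

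(c) *For every $d\ge4$, the non-hollow simplex*
$$S_d=\operatorname{conv}\big(e_1,\dots,e_d,\,-(1,1,1,2,\dots,2)\big)$$
*has covering radius $d/2$. It is not equivalent to any polytope obtained from the $T_l$ by direct sums and lattice translations.*

The inequality of Conjecture D holds for simplices of every dimension.

**Theorem 5.** *A lattice $d$-simplex $S$ with at least $k\ge1$ interior lattice points satisfies $\rho(S)\le\frac{d-1}2+\frac1{k+1}$.*

This is attained by $T_{d-1}\oplus[0,k+1]$, since $\rho$ is additive on direct sums [CSS]. I do not prove the inequality of Conjecture D for non-simplices with $k\ge2$. Nor do I classify the non-simplices attaining $d/2$, beyond showing that they are reflexive.

The method also applies to the problem that motivated [DHNP]. The *codegree* $\operatorname{cd}(P)$ is the least positive integer $c$ such that $cP$ is non-hollow. The *degree* is $s=d+1-\operatorname{cd}(P)$. Let $q(P)$ be the least $q$ such that $P$ has a lattice projection onto a unimodular $(d-q)$-simplex. Equivalently, it is the least $q$ such that $P$ is a Cayley sum of lattice polytopes in $\mathbb R^q$. Thus $q(P)<d$ means that $P$ has lattice width one.

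Answering a question of Batyrev and Nill, Haase, Nill and Payne [HNP] proved $q(P)\le(s^2+19s-4)/2$. Dickenstein and Nill [DN] conjectured $q(P)\le2s$, which is known for smooth polytopes [DN] and Gorenstein polytopes [HNP]. Higashitani [H] disproved this conjecture, but left open whether $d>2s$ implies width one.

**Theorem 6.** *Let $P$ be a lattice $d$-polytope of degree $s\ge1$.*

(a) *If $d>2s$, then $P$ has lattice width one.*

(b) *We have $q(P)\le4s-2$. If the lattice points of $P$ affinely generate $\mathbb Z^d$, then $q(P)\le2s$.*

(c) *There are lattice simplices with $q(P)/s$ arbitrarily close to $4$.*

Part (a) is sharp: twice a unimodular simplex of even dimension has $d=2s$ and width two.

### 1.3 Method and credit

From [DHNP] we take the rational invariant $\mu$, in terms of which Theorem 1 is stated. There one reduces by lattice projections, and then splits a lattice point of a cone into an integral part and a remainder in a fundamental parallelepiped. Our argument resembles this: we split the points of a *translate* of the lattice and average over all remainders. For a simplex, the average height is at most $(d+1+\sum 1/h_i)/2$, and $\sum1/h_i$ is exactly the $\mathbb Q$-codegree [DHNP, Proposition 3.9]. For a triangulated polytope, the contributions of the interior walls cancel.

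Lemma 7 is the projection lemma of [CSS], with the translation recorded. Describing covering radii of simplices through residue classes goes back to Kannan [Ka]. In Section 5, the reflection $y\mapsto-y$ is used as in Nill [N], the character product is a standard device from zero-sum theory, and simplices are built from binary codes as in [H].

## 2. Three lemmas

**Lemma 7.** *Let $Q\subset P$ be lattice polytopes of dimensions $l$ and $d$, with $1\le l<d$. Let $\pi$ be the projection along the direction space $L$ of $Q$, so that $\pi(Q)$ is a lattice point. If $a+tP$ is hollow and $\rho(Q)\le r<t$, then*
$$\pi(a)+r\,\pi(Q)+(t-r)\,\pi(P)$$
*is hollow. In particular, $\rho(P)\le\rho(Q)+\rho(\pi P)$.*

*Proof.* Suppose that $\pi(z)$ is an interior point of the displayed set for some $z\in\mathbb Z^d$. Then there is $p\in\operatorname{int}P$ with $a+rQ+(t-r)p\subset z+L$. This translate of $rQ$ contains a lattice point, because $r\ge\rho(Q)$. But it lies in the interior of $a+tP$, a contradiction.

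For the last assertion we may assume $\rho(P)>\rho(Q)$. Take $t=\rho(P)$ and $r=\rho(Q)$. ∎

Let $C\subset\mathbb R^{d+1}$ be the cone over $P\times\{1\}$. The last coordinate of $y\in\mathbb R^{d+1}$ is its *height*, written $|y|$.

**Lemma 8.** *Let $t>0$ and $x=(-a,t)$. Then $a+tP$ is hollow if and only if every point of $(x+\mathbb Z^{d+1})\cap\operatorname{int}C$ has height at least $t+1$.*

*Proof.* All heights lie in $t+\mathbb Z$. For $z\in\mathbb Z^d$, the point $(z-a,t)$ lies in $\operatorname{int}C$ exactly when $z\in\operatorname{int}(a+tP)$. A point of smaller height yields one of height $t$ on adding a positive integer multiple of $(v,1)$, where $v$ is a vertex of $P$. ∎

For $r\in\mathbb R$, let $\langle r\rangle$ be the representative of $r$ modulo $1$ in $(0,1]$.

**Lemma 9.** *Let $\Delta=\operatorname{conv}(0,v_1,\dots,v_n)$ be an $n$-simplex in $\mathbb R^n$, and suppose $p_i=w_iv_i\in\mathbb Z^n$ with $w_i>0$. Let $\Delta_i$ be the facet opposite $v_i$. Let $\ell_i$ be the primitive integral functional that vanishes on $\Delta_i$ and has $h_i:=\ell_i(p_i)>0$. For $x\in\mathbb R^n$, put $\theta_i=\langle\ell_i(x)\rangle$, and choose $y$ uniformly from*
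$$\Omega=(x+\mathbb Z^n)\cap\Big\{\sum y_ip_i:0<y_i\le1\Big\}.$$
*Then $y_i$ is uniform on $\{(\theta_i+j)/h_i:j=0,\dots,h_i-1\}$. Hence*
$$\mathbb E\,y_i=\frac12+\frac{\theta_i-\frac12}{h_i}.\tag{1}$$
*If $\varphi$ is the linear function with $\varphi(v_i)=1$ for all $i$, then*
$$\operatorname{Vol}(\Delta)\,\mathbb E\varphi(y)=\frac12\operatorname{Vol}(\Delta)\sum_iw_i+\sum_i\Big(\theta_i-\frac12\Big)\operatorname{Vol}(\Delta_i).\tag{2}$$

*Proof.* Let $M=\sum\mathbb Zp_j$. The set $\Omega$ represents each class of $x+\mathbb Z^n$ modulo $M$ exactly once. We have $y_i=\ell_i(y)/h_i$, and $\ell_i$ induces a surjective homomorphism $\mathbb Z^n/M\to\mathbb Z/h_i\mathbb Z$. This gives the distribution of $y_i$, and hence (1).

For (2), use $\varphi(y)=\sum w_iy_i$ together with
$$\operatorname{Vol}(\Delta)=\ell_i(v_i)\operatorname{Vol}(\Delta_i)=\frac{h_i}{w_i}\operatorname{Vol}(\Delta_i).\qquad∎$$

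**Cancellation.** Call the facets $\Delta_i$ *walls*. Suppose two such simplices lie on opposite sides of a common wall. Their functionals for that wall are $\ell$ and $-\ell$. If $\ell(x)\notin\mathbb Z$, then $\langle\ell(x)\rangle+\langle-\ell(x)\rangle=1$, so the two contributions of the wall to (2) cancel.

Given finitely many simplices, call $x$ *generic* if $\ell(x)\notin\mathbb Z$ for all their wall functionals. Generic points are dense.

## 3. The general bounds

**Proof of Theorem 1.** Write $\rho=\rho(P)$. By Lemma 8 there is $x_0$ such that all points of $(x_0+\mathbb Z^{d+1})\cap\operatorname{int}C$ have height at least $\rho+1$.

Triangulate $P$ into lattice simplices $S$. We apply Lemma 9 to each $\Delta=\operatorname{conv}(0,S\times\{1\})$, with all $w_i=1$. Then $\varphi$ is the height, $\operatorname{Vol}(\Delta)=\operatorname{Vol}(S)$, and each wall has the same normalized volume as the corresponding facet of $S$.

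Choose $c\in C$ arbitrarily small such that $x=x_0-c$ is generic. If $y\in(x+\mathbb Z^{d+1})\cap\operatorname{int}C$, then $y+c\in(x_0+\mathbb Z^{d+1})\cap\operatorname{int}C$, so $|y|\ge\rho+1-|c|$. This applies to every point of every set $\Omega$.

Now sum (2) over the triangulation. Interior walls cancel, and each boundary wall contributes at most half its volume. Therefore
$$(\rho+1-|c|)\operatorname{Vol}(P)\le\frac{d+1}2\operatorname{Vol}(P)+\frac12\operatorname{Vol}(\partial P).$$
Letting $c\to0$ gives the first inequality.

For every $p\in P$, decomposing $P$ into pyramids with apex $p$ gives
$$\operatorname{Vol}(P)=\sum_Fd_F(p)\operatorname{Vol}(F).\tag{3}$$
Taking $p$ in the core yields $\operatorname{Vol}(P)\ge\operatorname{Vol}(\partial P)/\mu(P)$, which is the second inequality. ∎

**Proof of Corollary 2.** In (3), take $p$ to be an interior lattice point. Then $d_F(p)\ge1$ for all $F$. So $\operatorname{Vol}(\partial P)\le\operatorname{Vol}(P)$, with equality only if all $d_F(p)=1$. Theorem 1 gives the first assertion.

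Every rational projection of $T_n$ is a non-hollow lattice polytope, so $\rho_j(T_n)\le j/2$. A coordinate projection maps $T_n$ onto $T_j$, and $\rho(T_j)=j/2$ by [GS]. ∎

**Proof of Theorem 3.** Triangulate $\partial P$ without new vertices, and cone from $0$. This triangulates $P$ into simplices $\Delta$. For each vertex $v$ of $P$, let $p_v=w_vv$ be the primitive lattice vector on its ray. On the cone over $\Delta$, the function $\varphi$ of Lemma 9 equals the gauge $\min\{t\ge0:y\in tP\}$.

Let $x$ be generic and sum (2) over all $\Delta$. Every wall lies in two simplices, so all wall terms cancel. Hence some point of $x+\mathbb Z^d$ has gauge at most
$$R=\frac1{2\operatorname{Vol}(P)}\sum_v\sum_{\Delta\ni v}w_v\operatorname{Vol}(\Delta).$$
Thus the closed set $RP+\mathbb Z^d$ contains all generic points, and $\rho(P)\le R$.

Let $v,v_2,\dots,v_d$ be the nonzero vertices of $\Delta$. Since $p_v$ is primitive,
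$$w_v\operatorname{Vol}(\Delta)=|\det(p_v,v_2,\dots,v_d)|=\operatorname{Vol}(\pi_v\Delta).$$

For fixed $v$, the simplices $\pi_v\Delta$ with $\Delta\ni v$ have disjoint interiors. Indeed, suppose $y=y'+\lambda v$ with $y\in\operatorname{int}\Delta$, $y'\in\operatorname{int}\Delta'$ and $\lambda\ge0$. Then $y$ is interior to the cones over both simplices, so $\Delta=\Delta'$.

The inner sum in $R$ is therefore at most $\operatorname{Vol}(\pi_vP)$. ∎

## 4. Simplices

### 4.1 Coordinates

Let $S$ be a lattice $d$-simplex with vertices $v_0,\dots,v_d$. Use coordinates on $\mathbb R^{d+1}$ with respect to the basis $(v_i,1)$. The cone $C$ becomes the nonnegative orthant, and the height becomes $|y|=\sum y_i$. The integer lattice becomes a lattice $\Lambda\supseteq\mathbb Z^{d+1}$ on which the height is integral. Conversely, every such $\Lambda$ defines a lattice simplex.

The $i$-th coordinate maps $\Lambda$ onto $\frac1{h_i}\mathbb Z$. A point $p\in S$ has coordinates $d_{F_i}(p)/h_i$. These sum to $1$, which gives $\mu(S)=\sum1/h_i$.

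For a lattice polytope $P$, put
$$\delta(P)=\rho(P)-\frac{\dim P-1}2.$$

Fix a hollow translate of $\rho(S)S$, and let $x$ be as in Lemma 8. Give $\Omega=(x+\Lambda)\cap(0,1]^{d+1}$ the uniform distribution. By Lemma 8, the function
$$N(y)=|y|-\rho(S)-1$$
takes nonnegative integer values on $\Omega$. Summing (1) gives
$$\delta(S)+\mathbb EN=\sum_i\frac{\theta_i-\frac12}{h_i}\le\frac{\mu(S)}2,\qquad\theta_i=\langle h_ix_i\rangle.\tag{4}$$

Let $B_i=\{y\in\Omega:y_i>1-1/h_i\}$. By Lemma 9, it has probability $1/h_i$. Let $Z(y)$ be the number of indices $i$ with $y\in B_i$.

An interior lattice point of $S$ is a vector $u\in\Lambda$ with $|u|=1$ and $1/h_i\le u_i<1$ for all $i$. Addition of $u$ modulo $\mathbb Z^{d+1}$ defines a permutation $\tau_u$ of $\Omega$. Put $W_u(y)=\#\{i:y_i+u_i>1\}$. Then
$$N(\tau_uy)=N(y)+1-W_u(y),\qquad Z\le W_u\le N+1.\tag{5}$$
The first inequality holds because $u_i\ge1/h_i$, and the second because $N(\tau_uy)\ge0$.

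### 4.2 Proof of Theorem 4

**(a)** Every class in $\Lambda/\mathbb Z^{d+1}$ has a representative of height one. So the stated condition is equivalent to:

$(\ast)$ each $\lambda\in\Lambda$ satisfies exactly one of the congruences $h_i\lambda_i\equiv c_i\pmod{h_i}$.

Let $u$ be an interior lattice point. Then $\mu(S)=\sum1/h_i\le\sum u_i=1$.

Suppose $\rho(S)=d/2$, that is, $\delta(S)=\frac12$. Then (4) forces $N\equiv0$, all $\theta_i=1$, and all $u_i=1/h_i$. Hence $Z=W_u$, and (5) gives $Z\equiv1$. So the sets $B_i=\{y_i=1\}$ partition $\Omega$. This is $(\ast)$ for the integers $c_i=-h_ix_i$.

Conversely, assume $(\ast)$. Now put $x_i=-c_i/h_i$ and $\Omega=(x+\Lambda)\cap(0,1]^{d+1}$. The sets $\{y_i=1\}$ partition $\Omega$ and have probabilities $1/h_i$. So $\sum1/h_i=1$, and therefore $u_i=1/h_i$.

When we add $u$ to a point of $\Omega$, exactly one coordinate exceeds $1$. Hence the height is constant on each orbit of $\tau_u$. On such an orbit, $y_i$ is uniform on $\{1/h_i,2/h_i,\dots,1\}$. The constant height is thus
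$$\sum_i\Big(\frac12+\frac1{2h_i}\Big)=\frac d2+1.$$
Every point of $x+\Lambda$ with positive coordinates lies in $\Omega+\mathbb Z_{\ge0}^{d+1}$, so it has at least this height. Apply Lemma 8 to a point of $x+\Lambda$ of height $d/2$. It shows that $\frac d2S$ has a hollow translate. By Corollary 2, $\rho(S)=d/2$.

**(b)** If $\rho(S)=d/2$, then $u=(1/h_i)_i$ lies in $\Lambda$. Applying $(\ast)$ to $\lambda=nu$ for $n\in\mathbb Z$ shows that the classes $c_i\bmod h_i$ partition $\mathbb Z$.

Conversely, for such a partition we have $\sum1/h_i=1$. Put $u=(1/h_i)_i$ and $\Lambda=\mathbb Z^{d+1}+\mathbb Zu$. This defines a simplex with heights $h_i$ and interior lattice point $u$, and it satisfies $(\ast)$.

**(c)** Let $m=d-1\ge3$. Partition $\mathbb Z$ into the four classes $0,1,m,m+1\bmod 2m$ and the $m-2$ classes $2,\dots,m-1\bmod m$. The simplex constructed from this partition in (b) is $S_d$. Indeed, the origin of $S_d$ has barycentric coordinates
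$$u=\tfrac1{2m}(1,1,1,1,2,\dots,2),$$
and together with the vertices it generates the affine lattice. Hence $\rho(S_d)=d/2$.

A lattice point of $S_d$ other than a vertex must be the vector of fractional parts of some $nu$ with $1\le n<2m$, and must have height one. For $n<m$ this vector has height $n$. For $n\ge m$ its first four coordinates already sum to at least $2$.

So the lattice points of $S_d$ are its vertices and the origin. Up to scaling they have a unique affine dependence, with coefficients $(1,1,1,1,2,\dots,2,-2m)$. At least one coefficient $2$ occurs, as $d\ge4$.

A polytope built from the $T_l$ by direct sums and lattice translations contains a copy of some $T_l$ with $l\ge1$. Its lattice points therefore have an affine dependence whose nonzero coefficients are $(1,\dots,1,-(l+1))$. The simplex $S_d$ has no such dependence. ∎

### 4.3 Proof of Theorem 5

We use the notation of §4.1 and induct on $d$. Let $U$ be a set of $k$ interior lattice points, with mean $\bar u$. Put $\kappa=1/(k+1)$, and suppose for a contradiction that $\delta(S)>\kappa$. For nonempty $A\subseteq U$, define
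$$\sigma(A)=1-\sum_j\min_{u\in A}u_j\ \ge0.$$

**Step 1.** *For each $i$, let $A_i\subseteq U$ be a nonempty set on which the $i$-th coordinate is constant. Then*
$$\mathbb EN\ge\sum_i\frac{\sigma(A_i)}{h_i}.\tag{6}$$

For any $u\in U$, equation (5) gives
$$\sum_{r=0}^{W_u-1}(N-r)=\binom{N+1}2-\binom{N\circ\tau_u}2 .$$
Since $\tau_u$ is a permutation, the right side has expectation $\mathbb EN$. On the left all terms are nonnegative, and the first $Z$ terms are each at least $N+1-Z$. Hence
$$\mathbb EN\ge\mathbb E\big[Z(N+1-Z)\big]=\sum_i\frac1{h_i}\,\mathbb E[N+1-Z\mid B_i].\tag{7}$$

Now fix $i$ and $u\in A_i$. For each $j$, put
$$b_j=u_j-\min_{u'\in A_i}u'_j,\qquad I_j=\Big(1-\frac1{h_j}-b_j,\ 1-\frac1{h_j}\Big].$$
Since $u_j-b_j\ge1/h_j$, we have $I_j\subseteq(1-u_j,\,1-1/h_j]$. So an index $j$ with $y_j\in I_j$ is counted by $W_u(y)$ but not by $Z(y)$. By (5),
$$N+1-Z\ge W_u-Z\ge\#\{j:y_j\in I_j\}.$$

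For a given $j$, choose $u'\in A_i$ with $u_j-u'_j=b_j$. The vector $u-u'\in\Lambda$ has $i$-th coordinate zero, so adding it modulo $\mathbb Z^{d+1}$ permutes $B_i$. Thus, conditional on $B_i$, the distribution of $y_j$ modulo $1$ is invariant under rotation by the rational number $b_j$.

A half-open arc of length $b_j$ contains exactly the fraction $b_j$ of each orbit of this rotation. Hence $\Pr(y_j\in I_j\mid B_i)=b_j$, and
$$\mathbb E[N+1-Z\mid B_i]\ge\sum_jb_j=\sigma(A_i).$$
Together with (7), this proves (6).

**Step 2.** *For each $i$, the set $A_i$ can be chosen so that*
$$\tfrac12-\sigma(A_i)\le\kappa\,h_i\bar u_i.\tag{8}$$

If the positive integers $h_iu_i$, $u\in U$, are distinct, their mean is at least $(k+1)/2$. Then any singleton satisfies (8). This case always applies when $d=1$.

Otherwise, some nonzero difference of points of $U$ has a support avoiding $i$. Let $J$ be an inclusion-minimal such support. Let $F$ be the face of $S$ with vertices $v_j$, $j\in J$. Then $1\le\dim F<d$. The projection $\pi$ along $F$ maps $S$ onto a lattice simplex of dimension $d-\dim F$.

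Let $k'=\#\pi(U)$ and $\kappa'=1/(k'+1)\le\frac12$. The points of $\pi(U)$ are interior to $\pi S$, so $\delta(\pi S)\le\kappa'$ by induction. Lemma 7 gives $\delta(S)\le\delta(F)+\delta(\pi S)-\frac12$. Together with Theorem 1 for $F$, this yields
$$\frac{\mu(F)}2\ge\delta(F)>\frac12+\kappa-\kappa'.\tag{9}$$

Let $A_i$ be a largest fibre of $\pi|_U$, and let $n$ be its size. Then $n\ge2$ and $k\le nk'$, so $n\kappa\ge\kappa'$. Differences of points of $A_i$ are supported in $J$. In particular, the $i$-th coordinate is constant on $A_i$.

By minimality, each nonzero such difference has support exactly $J$. It also lies in $\Lambda\cap\mathbb R^J$, the lattice of the cone over $F$. So for $j\in J$, the $j$-th coordinates of the $n$ points of $A_i$ differ pairwise by at least $1/h_j^F$, where the $h^F_j$ are the heights of $F$. Therefore
$$\sigma(A_i)=\sum_j\Big(\frac1n\sum_{u\in A_i}u_j-\min_{u\in A_i}u_j\Big)\ge\sum_{j\in J}\frac{n-1}{2h_j^F}=(n-1)\frac{\mu(F)}2 .$$
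By (9),
$$\sigma(A_i)-\Big(\frac12-\kappa\Big)\ge(n-2)\Big(\frac12-\kappa'\Big)+(n\kappa-\kappa')\ge0.$$
Since $h_i\bar u_i\ge1$, this proves (8).

**Conclusion.** By (4), (6) and (8),
$$\delta(S)\le\sum_i\frac{\frac12-\sigma(A_i)}{h_i}\le\kappa\sum_i\bar u_i=\kappa,$$
a contradiction. ∎

## 5. Cayley decompositions

We need a continuous version of the averaging argument. A *circuit* is a minimal affinely dependent set.

**Lemma 10.** *If $Q$ is the convex hull of a circuit of $l+2$ lattice points, then $\rho(Q)\le l/2$.*

*Proof.* Identify the lattice of the affine hull of $Q$ with $\mathbb Z^l$. Let the points be $a_0,\dots,a_{l+1}$. There is a relation $\sum c_i(a_i,1)=0$ in which all $c_i$ are nonzero integers.

Take $x$ as in Lemma 8 for a hollow translate of $\rho(Q)Q$, and write $x=\sum x_i(a_i,1)$. For each $r\in\mathbb R$, the point
$$y(r)=\sum_i\langle x_i+rc_i\rangle\,(a_i,1)$$
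lies in $x+\mathbb Z^{l+1}$ and in the interior of the cone over $Q$. Hence
$$\rho(Q)+1\le\int_0^1|y(r)|\,dr=\frac{l+2}2.\qquad∎$$

### Proof of Theorem 6

**Reduction to a simplex.** Suppose $d>2s$. Then $P$ has the following property, with $a=0$ and $t=d-s=\operatorname{cd}(P)-1$:

$(\dagger)$ the set $a+tP$ is hollow, $2a$ is a lattice point, $2t\in\mathbb Z$, and $t>\frac12\dim P$.

If the lattice points of $P$ are affinely dependent, choose a circuit among them. Let $Q$ be its convex hull and $l=\dim Q\ge1$. We have $l<\dim P$, since otherwise $t\le\rho(P)\le\rho(Q)\le\frac12\dim P$ by Lemma 10.

Apply Lemma 7 with $r=l/2$. The projection $\pi P$ again satisfies $(\dagger)$, with $t$ replaced by $t-l/2$ and $a$ replaced by $\pi(a)+\frac l2\pi(Q)$.

Repeating this, we reach a lattice projection of $P$ onto a simplex $S$ whose only lattice points are its vertices. Let $m=d-f\ge1$ be its dimension. It satisfies $(\dagger)$ with dilation factor
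$$t'=d-s-\frac f2\ \ge\ \frac{m+1}2.$$

Use the coordinates of §4.1 for $S$. Let $x$ be the point attached to this hollow translate by Lemma 8, and let $\Omega=(x+\Lambda)\cap(0,1]^{m+1}$. Then
$$2x\in\Lambda,\qquad|y|\ge t'+1\quad\text{for all }y\in\Omega.\tag{10}$$

**(a)** By (10), the coset $x+\Lambda$ is closed under negation. So for $y\in\Omega$, the point $y^*=(\langle-y_j\rangle)_j$ also lies in $\Omega$. Then
$$m+3\le|y|+|y^*|=m+1+\#\{j:y_j=1\}.$$
Thus at least two of $y_0,\dots,y_m$ equal $1$, and so at least one of $y_1,\dots,y_m$ does. It follows that
$$\prod_{j=1}^m\Big(1-e^{2\pi\mathrm i(x_j+\lambda_j)}\Big)=0\qquad\text{for all }\lambda\in\Lambda.$$

Expand the product as a sum over subsets $I\subseteq\{1,\dots,m\}$, and average over the finite group $\Lambda/\mathbb Z^{m+1}$. The empty set contributes $1$, and nontrivial characters average to zero. Hence, for some nonempty $I$, the sum $\sum_{j\in I}\lambda_j$ is an integer for all $\lambda\in\Lambda$.

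This sum defines an integral affine function on $S$. It equals $1$ on the vertices indexed by $I$, and $0$ on the other vertices, which include $v_0$. So $S$ has width one, and therefore so does $P$.

**(b)** If $d\le2s$, then $q(P)\le d\le2s\le4s-2$.

Otherwise, use the reduction. Let $n_0$ be the number of indices $i$ for which the height $h_i$ of $S$ is at least $2$. By (10) and (1),
$$t'+1\le\mathbb E|y|\le\sum_{i=0}^m\Big(\frac12+\frac1{2h_i}\Big)\le m+1-\frac{n_0}4.\tag{11}$$
Hence $n_0\le4(m-t')=4s-2f$. In particular, $f\le2s$.

If $n_0=0$, then $\Lambda=\mathbb Z^{m+1}$, so $S$ is unimodular and $q(P)\le f\le2s$. This case occurs whenever the lattice points of $P$ affinely generate the lattice, because their images are the vertices of $S$.

If $n_0>0$, the coordinates with $h_i=1$ define a lattice projection of $S$ onto a unimodular simplex of dimension $m+1-n_0$. So
$$q(P)\le f+n_0-1\le4s-f-1.$$
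This suffices when $f\ge1$.

When $f=0$, we have $x\in\Lambda$. So $\Omega$ contains $(1,\dots,1)$, whose height $d+1$ exceeds $t'+1=d-s+1$. The first inequality in (11) is then strict. Hence $n_0\le4s-1$ and $q(P)\le4s-2$.

**(c)** Fix an integer $D\ge2$ and $\varepsilon>0$. Let $r$ be large and put $n=r^2$. Choose $\chi_1,\dots,\chi_{n-1}\in\mathbb F_2^r$ independently and uniformly, and let $\chi_n$ be their sum. All words of the binary code
$$\Gamma=\{(g\cdot\chi_i)_{i=1}^n:g\in\mathbb F_2^r\}$$
have even weight.

For each nonempty proper subset $I$, the sum $\sum_{i\in I}\chi_i$ is uniform in $\mathbb F_2^r$. So the probability that such a sum vanishes for some $I$ with $1\le\#I\le D$ is at most $Dn^D2^{-r}$.

By Hoeffding's inequality, the probability that some word has weight above $(\frac12+\varepsilon)n+1$ is at most $2^re^{-2\varepsilon^2(n-1)}$. Both bounds tend to $0$ as $r\to\infty$. Fix a choice for which neither event occurs.

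Let $P$ be the $(n-1)$-simplex defined by $\Lambda=\mathbb Z^n+\frac12\Gamma$. The points of $\Lambda\cap(0,1]^n$ have heights $n-\frac12\operatorname{wt}(\gamma)$ for $\gamma\in\Gamma$, and the least of these heights is $\operatorname{cd}(P)$. Therefore
$$1\le s=\frac12\max_{\gamma\in\Gamma}\operatorname{wt}(\gamma)\le\Big(\frac14+\frac\varepsilon2\Big)n+\frac12 .$$

A lattice projection of $P$ onto a unimodular simplex with $b$ vertices partitions the vertices of $P$ into $b$ nonempty blocks. For each block $I$, the function $\sum_{i\in I}\lambda_i$ is integral on $\Lambda$, which means $\sum_{i\in I}\chi_i=0$. So every block has more than $D$ elements, and $b\le n/D$. Consequently
$$q(P)\ge n\Big(1-\frac1D\Big).$$
Taking $\varepsilon$ small, $D$ large and then $r$ large makes $q(P)/s$ arbitrarily close to $4$. ∎
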